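\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tcolorbox}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cB}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\spec}{\operatorname{spec}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\title[Log-Integrability for Sidon Series]{Quantitative Uniqueness and Log-Integrability for Sidon Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
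Zygmund's uniqueness theorem for series with Hadamard gaps has a quantitative form due to Nazarov. We extend it to every Sidon set in the dual of a compact connected abelian group. The $L^2$ norm of a function with Sidon spectrum is at most $\exp(C\log^B(2/|E|))$ times its $L^2$ norm on any set $E$ of positive measure, where $B$ and $C$ depend only on the Sidon constant. Consequently, every power of the logarithm of a nonzero Sidon series is integrable, and a power series in the disc with Sidon spectrum which is not in $H^2$ takes every complex value infinitely often.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a compact abelian group with Haar probability measure $|\cdot|$. For $\Lambda\subset\widehat G$, let $L^2_\Lambda$ be the space of functions in $L^2(G)$ with spectrum in $\Lambda$. We call $\Lambda$ a \emph{Sidon set with constant $K\ge1$} if
$$
\sum_{\lambda\in\Lambda}|\widehat f(\lambda)|\le K\|f\|_\infty
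$$
for every trigonometric polynomial $f\in L^2_\Lambda$. On $\T=\R/\Z$, the basic examples are Hadamard sets $\{\pm\lambda_k\}$ with $\lambda_{k+1}/\lambda_k\ge q>1$. We study the inequality
\begin{equation}\label{eq:zygmund}
\|f\|_{L^2(G)}\le M\,\|f\|_{L^2(E)},\qquad f\in L^2_\Lambda,
\end{equation}
where $E\subset G$ has positive measure.

Zygmund \cite{Zygmund} proved \eqref{eq:zygmund} for Hadamard sets. His theorem was later extended to Sidon sets in the duals of connected groups, and to $\Lambda(p)$ sets with $p>2$; see \cite{LopezRoss,Miheev,Hare}. In these results the constant $M$ depends on the set $E$ itself. They show that a nonzero $f\in L^2_\Lambda$ is nonzero almost everywhere, but do not estimate the measure of the set on which $f$ is small.

For that one needs a bound for $M$ in terms of $|E|$. Nazarov \cite{Nazarov} obtained $M\le\exp(C|E|^{-2-\ep})$ under Zygmund's arithmetic condition
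\begin{equation}\label{eq:R}
\sup_{v\ne0}\#\{(\lambda,\mu)\in\Lambda^2:\lambda-\mu=v\}<\infty .
\end{equation}
For Hadamard sets he improved the bound enough to show that all powers of $\log|f|$ are integrable \cite{NazarovLog}. Nazarov, Nishry, and Sodin \cite{NNS} proved the analogous result for Fourier series with random signs, with $M\le \exp(C\log^6(2/|E|))$, and applied it to the values of random Taylor series.

These proofs rest on counting representations of integers, or on independence. The Sidon condition does not supply either directly: a Sidon set need not satisfy \eqref{eq:R}, and need not be a finite union of Hadamard sets. To our knowledge, both parts of the following question have remained open.

\begin{question}\label{question}
Let $G$ be connected and let $\Lambda$ be a Sidon set. Does \eqref{eq:zygmund} hold with a constant that depends on $E$ only through its measure? Is $\log|f|$ integrable for every nonzero $f\in L^2_\Lambda$?
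\end{question}

We answer both parts affirmatively, with constants that depend on nothing but the Sidon constant.

\begin{tcolorbox}[colback=black!3,colframe=black!50,boxrule=0.4mm]
\begin{theorem}\label{thm:main}
For every $K\ge1$ there are $B,C<\infty$ with the following property. Let $G$ be a compact connected abelian group, and let $\Lambda\subset\widehat G$ be a Sidon set with constant $K$. Then
\begin{equation}\label{eq:main}
\|f\|_{L^2(G)}\le \exp\Big(C\log^B\frac{2}{|E|}\Big)\,\|f\|_{L^2(E)}
\end{equation}
for every $f\in L^2_\Lambda$ and every $E\subset G$ of positive measure.
\end{theorem}
\end{tcolorbox}

The following three consequences are derived in the Appendix.

\begin{corollary}[Log-integrability]\label{cor:log}
In the setting of Theorem \ref{thm:main}, if $\|f\|_2=1$, then
$$
\big\|\log|f|\big\|_{L^q(G)}\le C_K\,q^B,\qquad 1\le q<\infty.
$$
In particular, the geometric mean of a function in $L^2_\Lambda$ is comparable to its $L^2$ norm.
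\end{corollary}

\begin{corollary}[Value distribution]\label{cor:values}
Let $\Lambda$ be a Sidon set of positive integers with constant $K$, and let $F(z)=\sum_{n\in\Lambda}a_nz^n$ be analytic and nonconstant in the unit disc. Then, uniformly in $w\in\C$ and $0<r<1$,
$$
\int_0^1\log|F(re^{2\pi ix})-w|\,dx=\frac12\log\Big(|w|^2+\sum_n|a_n|^2r^{2n}\Big)+O_K(1).
$$
If $\sum|a_n|^2=\infty$, then $\sum_{F(z)=w}(1-|z|)=\infty$ for every $w\in\C$, where points are counted with multiplicity.
\end{corollary}

For the value distribution of Hadamard series, see Murai \cite{Murai}. The third consequence is an inequality of the type studied by Kovrizhkin \cite{Kovrizhkin} for lacunary spectra.

\begin{corollary}[Logvinenko--Sereda inequality for thin bands]\label{cor:LS}
Let $\Lambda\subset\Z$ be a Sidon set with constant $K$, let $0<\gamma\le1$, and put $M=\exp(C\log^B(2/\gamma))$. Suppose that $E\subset\R$ satisfies $|E\cap[j,j+1]|\ge\gamma$ for all $j\in\Z$. If $b\le 1/(20M)$ and $F\in L^2(\R)$ has spectrum in $\Lambda+[-b,b]$, then $\|F\|_{L^2(\R)}\le2M\|F\|_{L^2(E)}$.
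\end{corollary}

Our second result is the substitute for \eqref{eq:R}. We say that $g$ is an \emph{$m$-density} on $\T$ if $0\le g\le e^m$ and $\int g=1$. With respect to any such density, the characters in a Sidon set are nearly uncorrelated, except along a sparse graph which does not depend on the density.

\begin{tcolorbox}[colback=black!3,colframe=black!50,boxrule=0.4mm]
\begin{theorem}\label{thm:graph}
Let $\Lambda\subset\Z$ be a finite Sidon set with constant $K$, and let $m\ge2$ be an integer. There is a graph $\cG$ on $\Lambda$, with all degrees at most $C_Km^3$, such that every $m$-density $g$ satisfies
$$
\sum_{\substack{\lambda\ne\mu\\ \{\lambda,\mu\}\notin\cG}}|\widehat g(\lambda-\mu)|^2\le C_Km^5 .
$$
\end{theorem}
\end{tcolorbox}

The exponent $B$ that we obtain is very large and depends on $K$. Section \ref{sec:examples} shows that it cannot be smaller than $2$, but we do not determine its optimal value. We also do not treat general $\Lambda(p)$ sets, or bands of arbitrary width in Corollary \ref{cor:LS}.

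Here is an outline of the argument. Nazarov's spreading method reduces Theorem \ref{thm:main} to a dimension count: if $|E|\ge e^{-\ell}$, then a subspace of $L^2_\Lambda$ whose elements are all very small on $E$ should have dimension at most a power of $\ell$. Under \eqref{eq:R}, a count of this kind comes from the Hilbert--Schmidt norm of the off-diagonal part of the Gram matrix of the characters on $E$. For a Sidon set this norm may be infinite.

Theorem \ref{thm:graph}, which we prove by random sampling, confines the difficulty to clusters of boundedly many frequencies. A function may be small on $E$ because of cancellation inside these clusters. We therefore localize to a Bohr set on which each cluster acts as a single character. The smallness of the function then forces further cancellation, inside new clusters which are still of bounded size. After $O(\ell)$ repetitions there is more cancellation than Tur\'an's inequality allows.

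\section{Sidon Sets and Bohr Sets}\label{sec:tools}

Until the last paragraph of Section \ref{sec:spreading}, $G=\T$ and $\Lambda\subset\Z$ is a finite Sidon set with constant $K$. After a translation we may assume that $0\notin\Lambda$. The letter $C$ denotes constants depending only on $K$. We write $e_\lambda(x)=e^{2\pi i\lambda x}$, and $\|x\|$ for the distance from $x$ to $\Z$. For $Q\subset\Lambda$, put $f_Q=\sum_{\lambda\in Q}\widehat f(\lambda)e_\lambda$. For a finite set $V\subset\Z$ and an integer $s\ge1$, put
$$
\langle V\rangle_s:=\Big\{\sum_{v\in V}n_vv:\ n_v\in\Z,\ \sum_{v\in V}|n_v|\le s\Big\}.
$$

We use two classical inequalities. The first is Rudin's inequality \cite{Rudin,LopezRoss}:
\begin{equation}\label{eq:rudin}
\|f\|_q\le 2K\sqrt q\,\|f\|_2,\qquad f\in L^2_\Lambda,\quad q\ge2 .
\end{equation}
The second is Nazarov's form of Tur\'an's lemma.

\begin{lemma}[\cite{Nazarov}]\label{lem:turan}
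Let $p(y)=\sum_{j=1}^nc_je^{2\pi i\xi_jy}$ with $\xi_j\in\R$. If $I$ is an interval and $E\subset I$ has positive measure, then, with an absolute constant $C$,
$$
\sup_I|p|\le\Big(\frac{C|I|}{|E|}\Big)^{n-1}\sup_E|p|,\qquad
\|p\|_{L^2(I)}\le\Big(\frac{C|I|}{|E|}\Big)^{n}\|p\|_{L^2(E)}.
$$
\end{lemma}

The $L^2$ estimate follows from the first one by Chebyshev's inequality. We also record two elementary facts. If $g$ is an $m$-density with $m\ge1$, then
\begin{equation}\label{eq:holder}
\|F\|_{L^1(g)}\le\|F\|_{L^2(g)}\le\|F\|_{L^{2m}(g)}\le2\|F\|_{2m}.
\end{equation}
If $v_i\in\Z$ and $N_i$ are positive integers, the pigeonhole principle gives
\begin{equation}\label{eq:bohr}
\big|\{x\in\T:\|v_ix\|\le1/N_i\text{ for }1\le i\le k\}\big|\ge(N_1\cdots N_k)^{-1}.
\end{equation}

The next lemma is a form of Kahane's mesh condition \cite{Kahane}. Set $C_0=100K^2$.

\begin{lemma}\label{lem:mesh}
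Let $\Lambda'\subset\Lambda$ and $h\ge1$. Suppose that, on a set of measure at least $e^{-h}$, we have $\|\lambda x\|\le\frac16$ for all $\lambda\in\Lambda'$. Then $\#\Lambda'\le C_0h$. In particular, for every integer $j\ne0$,
\begin{equation}\label{eq:mesh}
\#\{\lambda\in\Lambda:j\lambda\in\langle V\rangle_s\}\le C_0\,\#V\log(6s).
\end{equation}
\end{lemma}

\begin{proof}
On the given set, $\operatorname{Re}\sum_{\lambda\in\Lambda'}e_\lambda\ge\#\Lambda'/2$. Thus \eqref{eq:rudin} with $q=2h$ gives $e^{-1/2}\#\Lambda'/2\le2K\sqrt{2h\,\#\Lambda'}$, which proves the first claim. For the second, use \eqref{eq:bohr} with $N_i=6s$ and apply the first claim to $j\Lambda$, which is also Sidon with constant $K$. If $V$ is empty, both sides vanish.
\end{proof}

Throughout, $R:=\lceil5C_0\rceil$. It bounds the size of the clusters mentioned in the Introduction.

\begin{lemma}\label{lem:components}
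Join distinct $\lambda,\mu\in\Lambda$ when $\lambda-\mu\in\langle V\rangle_s$. The connected components with at least $R$ elements contain at most $C\,\#V\log(6s)$ points in total.
\end{lemma}

\begin{proof}
Let $\Lambda'$ be the union of these components, and assume it is nonempty. Choose a maximal family of disjoint connected sets of size $R$, and let $Y$ contain one point from each. Then $R\,\#Y\le\#\Lambda'$. Every point of $\Lambda'$ lies in a connected set of size $R$, which must meet one of the chosen sets. Hence $\Lambda'\subset Y+\langle V\rangle_{2Rs}$.

If $\|yx\|\le\frac1{12}$ for $y\in Y$ and $\|vx\|\le\frac1{24Rs}$ for $v\in V$, then $\|\lambda x\|\le\frac16$ for $\lambda\in\Lambda'$. By \eqref{eq:bohr} and Lemma \ref{lem:mesh},
$$
\#\Lambda'\le C_0\,\#Y\log12+C_0\,\#V\log(24Rs)\le\tfrac12\#\Lambda'+C_0\,\#V\log(24Rs),
$$
and the lemma follows.
\end{proof}

\begin{lemma}[Chang \cite{Chang}]\label{lem:chang}
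Let $g$ be an $m$-density, $m\ge1$, and let $0<\sigma<1$. Then $\{v:|\widehat g(v)|\ge\sigma\}\subset\langle V\rangle_k$ for some $V$ and $k\ge1$ with $\#V\le k\le Cm\sigma^{-2}$.
\end{lemma}

\begin{proof}
Let $V$ be a maximal quasi-independent subset of $\{v:|\widehat g(v)|\ge\sigma\}$, that is, one with no nontrivial relation with coefficients $0,\pm1$. Maximality gives the inclusion. Quasi-independent sets are Sidon with an absolute constant \cite{LopezRoss}. For suitable unimodular $\omega_v$, \eqref{eq:holder} and \eqref{eq:rudin} therefore give $\sigma\,\#V\le\|\sum_{v\in V}\omega_ve_v\|_{L^1(g)}\le C\sqrt{m\,\#V}$.
\end{proof}

\section{A Sparse Graph Carrying the Correlations}\label{sec:graph}

In this section we prove Theorem \ref{thm:graph}. As in the work of Pisier \cite{Pisier} and Bourgain \cite{Bourgain}, we extract subsets without short relations by random sampling. The additional point is to determine which \emph{pairs} of frequencies survive the extraction together.

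We first describe the extraction. Set
$$
p:=\big(64\,C_0\,m\log(48m)\big)^{-1}.
$$
Say that an integer $w$ is \emph{spanned} by $V\subset\Z$ if $jw\in\langle V\rangle_{4m}$ for some $1\le j\le4m$. Let $(w_i)_{i\in I}$ be integers indexed by a finite ordered set, and let $X\subset I$ contain each index independently with probability $p$. Let $\cB_i$ be the event that $w_i$ is spanned by $\{w_k:k\in X,\ k>i\}$, and let $X'$ be the set of $i\in X$ for which $\cB_i$ fails.

\begin{lemma}\label{lem:sample}
For every $m$-density $g$ and every outcome of $X$,
$$
\sum_{i\in X'}|\widehat g(w_i)|^2\le8m,\qquad
\sum_{i\ne k\in X'}|\widehat g(w_i-w_k)|^2\le16m^2 .
$$
\end{lemma}

\begin{proof}
There is no relation $\sum_{i\in X'}n_iw_i=0$ with $0<\sum|n_i|\le4m$, since $\cB_i$ would hold for the first index with $n_i\ne0$. Thus the functions $e_{w_i}$, $i\in X'$, have the same mixed moments up to order $4m$ as independent variables $z_i$ uniformly distributed on the unit circle.

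Let $S$ be the second sum and put $\Phi=\sum_{i\ne k\in X'}\widehat g(w_i-w_k)e_{w_i-w_k}$, so that $S=\int\Phi g$. By hypercontractivity \cite{Weissler}, the $L^q$ norm of $\sum_{i\ne k}c_{ik}z_i\overline{z_k}$ is at most $(q-1)(\sum|c_{ik}|^2)^{1/2}$ for $q\ge2$. Hence \eqref{eq:holder} gives $S\le2\|\Phi\|_{2m}\le4m\sqrt S$. The first sum is treated in the same way, using the constant $\sqrt{q-1}$ for $\sum c_iz_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
We construct a directed graph with small out-degrees, and then prune it.

\medskip
\noindent\textbf{Step 1: Ordering $\Lambda$.}
Let $X$ be a random subset of $\Lambda$ as above, and let $\Lambda'\subset\Lambda$ be nonempty. By \eqref{eq:mesh}, the expected number of elements of $\Lambda'$ spanned by $X\cap\Lambda'$ is at most
$$
4m\,C_0\log(24m)\,p\,\#\Lambda'\le\#\Lambda'/8 .
$$
So some element of $\Lambda'$ is spanned with probability at most $\frac18$. Starting from $\Lambda$ and repeatedly removing such an element, we order $\Lambda$ so that the family $w_\lambda=\lambda$ satisfies $\Prob(\cB_\lambda)\le\frac18$ for all $\lambda$.

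\medskip
\noindent\textbf{Step 2: Influential pairs.}
For $\lambda$ earlier than $\mu$, draw an arrow $\lambda\to\mu$ if $\Prob(\cB_\lambda\mid\mu\in X)>\frac14$. The variables $(\mathbf 1_{\mu\in X}-p)/\sqrt{p(1-p)}$ are orthonormal, and each arrow leaving $\lambda$ gives $\mathbf 1_{\cB_\lambda}$ a coefficient at least $\sqrt p/8$ in this system. By Bessel's inequality, at most $8/p$ arrows leave $\lambda$.

If $\lambda$ is earlier than $\mu$ and there is no arrow between them, then
$$
\Prob(\lambda,\mu\in X')\ge p^2\big(1-\Prob(\cB_\lambda\mid\mu\in X)-\Prob(\cB_\mu)\big)\ge p^2/2 .
$$
Taking expectations in Lemma \ref{lem:sample}, we see that the pairs without an arrow contribute at most $32m^2p^{-2}$ to the sum in the theorem.

\medskip
\noindent\textbf{Step 3: Pruning.}
Split the arrows into at most $8/p$ families, in each of which the tails are distinct. Fix one family. Write its arrows as $\lambda\to\mu(\lambda)$ and put $w_\lambda=\lambda-\mu(\lambda)$. We process these arrows as follows, where $\Lambda'$ denotes the set of tails of the unprocessed arrows and $H$ the set of their heads.

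If some element of $H$ receives fewer than $1/p$ unprocessed arrows, we \emph{keep} all of these arrows. Otherwise $\#H\le p\,\#\Lambda'$. In this case put $V=\{w_\nu:\nu\in X\cap\Lambda'\}$. If $\lambda\in\Lambda'$ and $jw_\lambda\in\langle V\rangle_{4m}$ with $1\le j\le4m$, then $j\lambda\in\langle H\cup V\rangle_{8m}$. By \eqref{eq:mesh}, the expected number of $\lambda\in\Lambda'$ for which $w_\lambda$ is spanned by $V$ is at most
$$
4m\,C_0\log(48m)\cdot2p\,\#\Lambda'=\#\Lambda'/8 .
$$
We choose one $\lambda\in\Lambda'$ for which this has probability at most $\frac18$, and \emph{discard} its arrow. We continue until every arrow has been kept or discarded.

Each vertex receives fewer than $1/p$ kept arrows from this family. The integers $w_\lambda$ of the discarded arrows, in the order of their removal, form a family with $\Prob(\cB_\lambda)\le\frac18$. Each index of this family belongs to $X'$ with probability at least $7p/8$, so Lemma \ref{lem:sample} gives
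$$
\sum_{\text{discarded}}|\widehat g(w_\lambda)|^2\le10m/p .
$$

Let $\cG$ consist of the kept arrows from all the families, with directions forgotten. Its degrees are at most $8p^{-1}+8p^{-2}\le Cm^3$. The sum over pairs outside $\cG$ is at most $32m^2p^{-2}+160\,mp^{-2}\le Cm^5$.
\end{proof}

We will use the theorem through an almost-orthogonality statement. Fix
$$
\delta:=\frac1{100(R+2)}.
$$
It is important that $\delta$ does not depend on $m$.

\begin{lemma}\label{lem:orthogonality}
Let $g$ be an $m$-density, $m\ge2$. Let $\pi$ be a partition of $\Lambda$ such that $|\widehat g(\lambda-\mu)|\le\delta$ whenever $\lambda$ and $\mu$ lie in different classes. Then, for all $h$ in a subspace of $L^2_\Lambda$ of codimension at most $Cm^8$,
$$
\sum_{Q\in\pi}\|h_Q\|_{L^2(g)}^2\le\|h\|_{L^2(g)}^2+\tfrac1{100}\|h\|_2^2 .
$$
\end{lemma}

\begin{proof}
The difference $\|h\|_{L^2(g)}^2-\sum_Q\|h_Q\|^2_{L^2(g)}$ is the quadratic form of the Hermitian matrix $T$ whose entries are $\widehat g(\mu-\lambda)$ for $\lambda,\mu$ in different classes, and zero otherwise. Let $D=Cm^3$ bound the degrees of $\cG$, and write $T=T_1+T_2+T_3$ as follows.

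The matrix $T_1$ contains the entries outside $\cG$. By Theorem \ref{thm:graph}, it has at most $Cm^5$ eigenvalues of modulus greater than $\delta$. The matrix $T_2$ contains the entries on $\cG$ of modulus less than $\delta/D$, so $\|T_2\|\le\delta$. The remaining entries form $T_3$. Apply Lemma \ref{lem:chang} with $\sigma=\delta/D$, and then Lemma \ref{lem:components}. After deleting at most $Cm^7\log m$ rows and the corresponding columns, each row of $T_3$ has at most $R$ nonzero entries, so its norm is at most $R\delta$.

Restrict to those $h$ whose coefficient vectors are orthogonal to the exceptional eigenvectors of $T_1$ and vanish at the deleted indices. For them, the form of $T$ has modulus at most $(R+2)\delta\|h\|_2^2$.
\end{proof}

\section{A Dimension Bound for Functions That Are Small on a Set}\label{sec:dimension}

The main step towards Theorem \ref{thm:main} is the following count. Set $A:=5(R+1)!$.

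\begin{proposition}\label{prop:dimension}
There is $\ell_0=\ell_0(K)$ such that the following holds for every integer $\ell\ge\ell_0$. Suppose that $|E|\ge e^{-\ell}$, and that $U\subset L^2_\Lambda$ is a subspace with
$$
\|f\|_{L^2(E)}\le e^{-A\ell}\|f\|_2\qquad\text{for all }f\in U.
$$
Then $\dim U<\ell^A$.
\end{proposition}

We argue by contradiction, so we may assume that $\dim U=n:=\ell^A$. Put
$$
J:=4(R+1)!\,\ell,\qquad m:=\ell^4,
$$
and let $\cG$ be the graph of Theorem \ref{thm:graph} for this $m$. All estimates below hold once $\ell$ is large in terms of $K$. In particular, $\cG$ has degrees less than $\ell^{13}$.

For a subspace $U'\subset U$ with orthonormal basis $(f_i)$ and a partition $\pi$ of $\Lambda$, define
$$
W_{U',\pi}(x):=\sum_i\sum_{Q\in\pi}|(f_i)_Q(x)|^2 .
$$
This is the trace on $U'$ of a non-negative quadratic form. It is therefore independent of the basis, and does not increase when $U'$ is replaced by a subspace. For the partition into singletons it equals $\dim U'$. For $U'=U$ and the partition with one class, we denote it by $W(x)$.

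Call $x\in\T$ \emph{degenerate} if there are a subspace $U'\subset U$ of codimension at most $\ell^{35}$, and a partition $\pi$ of $\Lambda$ into cliques of $\cG$ with at most $R$ elements each, such that
$$
W_{U',\pi}(x)\le2^{-J}n .
$$
By compactness, the set $Z$ of degenerate points is closed.

\begin{lemma}\label{lem:rare}
We have $|Z|<e^{-\ell}/4$.
\end{lemma}

\begin{lemma}\label{lem:iteration}
If $|E_0|\ge e^{-\ell}/4$ and $W\le4^{-J}$ on $E_0$, then $E_0$ meets $Z$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:dimension}]
Since $\int_EW\le ne^{-2A\ell}$, the part of $E$ where $W>4^{-J}$ has measure at most $4^Jne^{-2A\ell}\le e^{-\ell}/4$. Remove this part and $Z$ from $E$. By Lemma \ref{lem:rare}, what remains has measure at least $e^{-\ell}/2$. This contradicts Lemma \ref{lem:iteration}.
\end{proof}

\subsection{Cancellation inside cliques is rare}

\begin{proof}[Proof of Lemma \ref{lem:rare}]
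Let $\mu_1,\dots,\mu_r$ be distinct integers, $r\le R$. The determinant $\Delta(x_1,\dots,x_r)=\det(e_{\mu_a}(x_b))$ is a trigonometric polynomial on $\T^r$ with $r!$ distinct frequencies and unimodular coefficients. Choose $\omega\in\Z^r$ having distinct inner products with these frequencies. Applying Lemma \ref{lem:turan} to $t\mapsto\Delta(x+t\omega)$ and integrating in $x$, we obtain
\begin{equation}\label{eq:det}
|\{x\in\T^r:|\Delta(x)|\le\ep\}|\le C\ep^{1/R!},\qquad0<\ep<1 .
\end{equation}

Suppose that $|Z|\ge e^{-\ell}/4$. Put $\ep=e^{-(R+1)!\,\ell}$ and $L=R\ell^{13R}$, and choose $x_1,\dots,x_L$ independently and uniformly from $Z$. Call $\lambda\in\Lambda$ \emph{bad} if, for some clique containing $\lambda$ with $r\le R$ elements and some $r$ of the points $x_j$, the corresponding determinant has modulus at most $\ep$. There are at most $\ell^{13R}$ such cliques. Hence \eqref{eq:det} gives
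$$
\Prob(\lambda\text{ is bad})\le\ell^{13R}L^R(4e^\ell)^R\cdot Ce^{-(R+1)\ell}\le\tfrac14 .
$$
For an orthonormal basis $(f_i)$ of $U$, the weights $p_\lambda=\sum_i|\widehat{f_i}(\lambda)|^2$ have sum $n$. We may therefore fix the points so that $\sum_{\lambda\text{ bad}}p_\lambda\le n/4$.

Let $U_j$ and $\pi_j$ be a subspace and a partition showing that $x_j$ is degenerate. The space $U^*=\bigcap_jU_j$ has dimension at least $n-L\ell^{35}\ge n/2$. Let $Q_j(\lambda)$ be the class of $\pi_j$ containing $\lambda$. By the pigeonhole principle, some clique occurs at least $R$ times among $Q_1(\lambda),\dots,Q_L(\lambda)$. If $\lambda$ is not bad, Cramer's rule for this clique gives
$$
|\widehat f(\lambda)|^2\le(R!/\ep)^2\sum_{j=1}^L|f_{Q_j(\lambda)}(x_j)|^2,\qquad f\in L^2_\Lambda .
$$
Sum over all $\lambda$ that are not bad and over an orthonormal basis of $U^*$. The left side sums to at least $\dim U^*-\sum_{\lambda\text{ bad}}p_\lambda$. Thus
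$$
\frac n4\le(R!/\ep)^2R\sum_{j=1}^LW_{U^*,\pi_j}(x_j)\le(R!/\ep)^2RL\,2^{-J}n .
$$
This is impossible for large $\ell$, since $\ep^{-2}2^{-J}=(e^2/16)^{(R+1)!\,\ell}$.
\end{proof}

\subsection{Smallness forces cancellation inside cliques}

The proof of Lemma \ref{lem:iteration} has $J$ rounds. To keep the total number of auxiliary frequencies linear in $J$, we measure density relative to a polynomial weight and increase it by Riesz factors. This device is related to the local forms of Chang's lemma in additive combinatorics; see \cite{Sanders}.

\begin{proof}[Proof of Lemma \ref{lem:iteration}]
Put $s_r=2^{5Jr}$. For $0\le r\le J$ we construct a finite set $V_r\subset\Z$, a trigonometric polynomial $\psi_r$, a set $E_r\subset E_0$, a partition $\pi_r$ of $\Lambda$, and a subspace $U_r\subset U$, such that:
\begin{enumerate}
\item[(i)] $\psi_r\ge0$, $\int\psi_r=1$, and $\spec\psi_r\subset\langle V_r\rangle_{s_r}$;
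\item[(ii)] $\int_{E_r}\psi_r\ge e^{-\ell}\,4^{-r-1}(1+\delta)^{\#V_r}$;
\item[(iii)] every $Q\in\pi_r$ has at most $R$ elements, and $Q-Q\subset\langle V_r\rangle_{Rs_r}$;
\item[(iv)] $U_r$ has codimension at most $r\ell^{33}$ in $U$, and $W_{U_r,\pi_r}\le2^{-r}n$ on $E_r$.
\end{enumerate}
Note that (i) and (ii) imply $\#V_r\le CJ$. We begin with $V_0=\varnothing$, $\psi_0=1$, $U_0=U$, and the partition into singletons. Suppose that stage $r<J$ has been constructed. Write $V_r=\{v_1,\dots,v_k\}$ and $\alpha=\int_{E_r}\psi_r$.

\medskip
\noindent\textbf{Step 1: Localization to a Bohr set.}
Put $\rho=2^{-3J}/s_r$ and $N=2^{4J}s_r$. The Fej\'er kernel $F_N$ has degree less than $N$, and its integral over $\{\|t\|>\rho\}$ is at most $(N\rho)^{-1}=2^{-J}$. For $y\in\T^k$ define
$$
\Phi_y(x)=\prod_{i=1}^kF_N(v_ix-y_i),\qquad \Omega_y=\{x:\|v_ix-y_i\|\le\rho\text{ for all }i\}.
$$
For each $x$, we have $\int\Phi_y(x)\,dy=1$ and $\int\Phi_y(x)\mathbf 1_{\Omega_y}(x)\,dy\ge1-k2^{-J}\ge\frac12$. By Fubini's theorem, there is $y$ such that
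$$
\int_{E_r\cap\Omega_y}\psi_r\Phi_y\ge\frac\alpha2\int\psi_r\Phi_y>0 .
$$
Put $E'=E_r\cap\Omega_y$ and $\psi=\psi_r\Phi_y/\int\psi_r\Phi_y$. When $k=0$, take $E'=E_r$ and $\psi=\psi_r$.

\medskip
\noindent\textbf{Step 2: Removing large Fourier coefficients.}
Suppose that some $v\notin\spec\psi$ satisfies $|\int_{E'}\psi e_v|>\delta\int_{E'}\psi$. For a suitable unimodular $\omega$, replace $\psi$ by $\psi\,(1+\operatorname{Re}\omega e_v)$. This is still non-negative with integral $1$, and $\int_{E'}\psi$ has grown by a factor at least $1+\delta$. The process must therefore stop after at most $CJ$ replacements.

Let $\psi_{r+1}$ be the final polynomial, and let $V_{r+1}$ consist of $V_r$ and all the frequencies $v$ that were used. Property (i) holds, because $s_r+kN+CJ\le s_{r+1}$. Moreover,
\begin{equation}\label{eq:density}
\int_{E'}\psi_{r+1}\ge\tfrac12e^{-\ell}\,4^{-r-1}(1+\delta)^{\#V_{r+1}},
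\end{equation}
so $\#V_{r+1}\le CJ$. Define
$$
g:=\mathbf 1_{E'}\psi_{r+1}\Big/\int_{E'}\psi_{r+1}.
$$
By construction, $|\widehat g(v)|\le\delta$ for $v\notin\langle V_{r+1}\rangle_{s_{r+1}}$. Also,
$$
\|\psi_{r+1}\|_\infty\le\#\spec\psi_{r+1}\le(3s_{r+1})^{\#V_{r+1}}\le e^{CJ^3}.
$$
Since $m=\ell^4$, it follows that $g$ is an $m$-density.

\medskip
\noindent\textbf{Step 3: Replacing each class by a single frequency.}
Fix $x_0\in E'$, and a point $\lambda_Q$ in each $Q\in\pi_r$. For $f\in L^2_\Lambda$, define
$$
\widetilde f(x):=\sum_{Q\in\pi_r}f_Q(x_0)\,e_{\lambda_Q}(x-x_0),\qquad\text{so that}\qquad\|\widetilde f\|_2^2=\sum_{Q\in\pi_r}|f_Q(x_0)|^2 .
$$
We claim that
\begin{equation}\label{eq:collapse}
\|\widetilde f-f\|_{L^2(g)}\le2^{-2J}\|f\|_2 .
\end{equation}
For $\lambda\in Q$, use (iii) to write $\lambda_Q-\lambda=\sum_in_i(\lambda)v_i$ with $|n_i(\lambda)|\le Rs_r$. For $x\in E'$ we have $v_i(x-x_0)\equiv\theta_i(x)$ modulo $1$, with $|\theta_i(x)|\le2\rho$. Hence, on $E'$,
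$$
\widetilde f=\sum_\lambda\widehat f(\lambda)\,e_\lambda\,e^{2\pi i\,n(\lambda)\cdot\theta}
=f+\sum_{\beta\ne0}\frac{(2\pi i\theta)^\beta}{\beta!}\sum_\lambda n(\lambda)^\beta\widehat f(\lambda)e_\lambda,
$$
where $\beta$ runs over multi-indices. By \eqref{eq:holder} and \eqref{eq:rudin}, the inner sum has $L^2(g)$ norm at most $C\sqrt m\,(Rs_r)^{|\beta|}\|f\|_2$. The left side of \eqref{eq:collapse} is thus at most
$$
C\sqrt m\,\big(\exp(4\pi kR\,2^{-3J})-1\big)\|f\|_2,
$$
which proves the claim.

\medskip
\noindent\textbf{Step 4: The new partition.}
Let $\pi$ be the partition of $\Lambda$ into connected components, where $\lambda$ and $\mu$ are joined if $\lambda-\mu\in\langle V_{r+1}\rangle_{s_{r+1}}$. Lemma \ref{lem:orthogonality} applies to $g$ and $\pi$. By (iii), each class of $\pi$ is a union of classes of $\pi_r$. Therefore $(\widetilde f)_Q=\widetilde{f_Q}$ for $Q\in\pi$.

By Lemma \ref{lem:components}, the classes of $\pi$ with at least $R$ elements contain at most $CJ^3$ points. Break these classes into singletons to obtain $\pi_{r+1}$, which satisfies (iii). Let $U_{r+1}$ consist of those $f\in U_r$ for which $\widehat f$ vanishes on the broken classes and $\widetilde f$ lies in the subspace of Lemma \ref{lem:orthogonality}. Its codimension in $U_r$ is at most $CJ^3+Cm^8\le\ell^{33}$.

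Let $f\in U_{r+1}$ have norm $1$. We apply \eqref{eq:collapse} to each $f_Q$, then Lemma \ref{lem:orthogonality}, and then \eqref{eq:collapse} to $f$:
\begin{align*}
\sum_{Q\in\pi_{r+1}}\|f_Q\|_{L^2(g)}^2
&\le2\sum_{Q\in\pi}\|(\widetilde f)_Q\|^2_{L^2(g)}+2\cdot2^{-4J}\\
&\le4\|f\|_{L^2(g)}^2+\frac1{50}\sum_{Q\in\pi_r}|f_Q(x_0)|^2+6\cdot2^{-4J}.
\end{align*}
Sum over an orthonormal basis of $U_{r+1}$. Since $W\le4^{-J}$ on $E'$ and $x_0\in E_r$,
$$
\int W_{U_{r+1},\pi_{r+1}}\,g\le4\cdot4^{-J}+\frac{2^{-r}n}{50}+6\cdot2^{-4J}n\le2^{-r-2}n .
$$
Let $E_{r+1}=\{x\in E':W_{U_{r+1},\pi_{r+1}}(x)\le2^{-r-1}n\}$. Then (iv) holds, and $\int_{E_{r+1}}g\ge\frac12$. Together with \eqref{eq:density} this gives (ii), and the construction is complete.

\medskip
\noindent\textbf{Step 5: Almost all final classes are cliques.}
By \eqref{eq:bohr}, the set $\{x:\|vx\|\le(6Rs_J)^{-1}\text{ for }v\in V_J\}$ has measure at least $e^{-CJ^3}\ge e^{-m}$. Its normalized indicator is an $m$-density. By (iii), its Fourier coefficient at $\lambda-\mu$ has modulus at least $\frac12$ whenever $\lambda$ and $\mu$ lie in the same class of $\pi_J$. Theorem \ref{thm:graph} now shows that all but $Cm^5$ classes of $\pi_J$ are cliques of $\cG$.

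Break the remaining classes into singletons, and pass to the subspace of $U_J$ on which the corresponding Fourier coefficients vanish. The total codimension is at most $J\ell^{33}+Cm^5\le\ell^{35}$, and the bound in (iv) persists. So every point of $E_J$ is degenerate, and $E_J$ is nonempty by (ii).
\end{proof}

\section{From the Dimension Bound to Quantitative Uniqueness}\label{sec:spreading}

We now deduce Theorem \ref{thm:main} by the spreading method of Nazarov \cite{Nazarov} and Nazarov, Nishry, and Sodin \cite{NNS}. The scheme of this section is theirs, and we give the details in the form that we need.

Put $c=(32K^2)^{-2}$. By \eqref{eq:rudin} with $q=4$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:large}
\|f\|_2\le2\|f\|_{L^2(E)}\qquad\text{if }f\in L^2_\Lambda\text{ and }|E|\ge1-c .
\end{equation}

\begin{lemma}[Spreading]\label{lem:spreading}
Let $\ell\ge\ell_0$ be an integer and $n=\ell^A$. Suppose that $f\in L^2_\Lambda$ and $2e^{-\ell}\le|E|\le1-c$. Then there is $\widetilde E\supset E$ such that
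$$
|\widetilde E|\ge\Big(1+\frac c{4n}\Big)|E|,\qquad\|f\|_{L^2(\widetilde E)}\le e^{Cn\ell}\|f\|_{L^2(E)} .
$$
\end{lemma}

\begin{proof}
Assume that $\|f\|_2=1$. Since $f$ is a trigonometric polynomial, $\|f\|_{L^2(E)}>0$.

\medskip
\noindent\textbf{Step 1: Small shifts of $f$ are almost linearly dependent.}
The function $t\mapsto|E\setminus(E-t)|$ is continuous, vanishes at $0$, and has mean $|E|(1-|E|)\ge c|E|$. Let $\tau\in(0,1)$ be the first point at which it equals $\eta:=c|E|/(2n)$. For $0\le t\le\tau$, the set $E_t=\bigcap_{j=0}^n(E-jt)$ has measure at least $|E|-n\eta\ge e^{-\ell}$.

By Proposition \ref{prop:dimension}, the form $\|\cdot\|^2_{L^2(E_t)}$ on $L^2_\Lambda$ has fewer than $n$ eigenvalues that are at most $e^{-2A\ell}$. Choose a unit vector $(a_0,\dots,a_n)$ such that $h=\sum_ja_jf(\cdot+jt)$ is orthogonal to the corresponding eigenvectors. Then
$$
\|h\|_2\le e^{A\ell}\|h\|_{L^2(E_t)}\le\kappa/2,\qquad\kappa:=2e^{A\ell}\sqrt{n+1}\,\|f\|_{L^2(E)} .
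$$
By continuity and compactness, we can make the vector piecewise constant in $t$, at the cost of replacing $\kappa/2$ by $\kappa$. Put $q_t(z)=\sum_ja_j(t)z^j$ and
$$
S(\lambda):=\kappa+\Big(\frac1\tau\int_0^\tau|q_t(e^{2\pi i\lambda t})|^2\,dt\Big)^{1/2}.
$$
Plancherel's theorem gives $\sum_\lambda|\widehat f(\lambda)|^2S(\lambda)^2\le4\kappa^2$.

\medskip
\noindent\textbf{Step 2: The spectrum concentrates near $n$ points.}
Put $\vartheta(\xi)=\min(1,\tau|\xi|)$. For $\xi\ne0$, the set of $t\in[0,\tau]$ with $\|t\xi\|\le\ep\vartheta(\xi)$ has measure at most $4\ep\tau$. Let $\xi_0,\dots,\xi_n$ be distinct integers, and take $\ep=1/(8n^2)$. For at least half of the $t\in[0,\tau]$, the points $z_j=e^{2\pi i\xi_jt}$ satisfy $|z_j-z_k|\ge\vartheta(\xi_j-\xi_k)/(2n^2)$ for all $j\ne k$. For these $t$, Lagrange interpolation gives
$$
1\le\max_{|z|=1}|q_t(z)|\le(4n^2)^n\sum_{k=0}^n\frac{|q_t(z_k)|}{\prod_{j\ne k}\vartheta(\xi_k-\xi_j)} .
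$$
Averaging in $t$, we obtain
\begin{equation}\label{eq:lagrange}
1\le(Cn)^{2n}\max_{0\le k\le n}\frac{S(\xi_k)}{\prod_{j\ne k}\vartheta(\xi_k-\xi_j)} .
\end{equation}

Fix a finite set of at least $n+1$ integers containing $\Lambda$. Choose distinct $\xi_1,\dots,\xi_n$ in it to minimize
$$
\prod_kS(\xi_k)\Big/\prod_{j<k}\vartheta(\xi_j-\xi_k).
$$
For any other $\xi_0$ in this set, minimality shows that the maximum in \eqref{eq:lagrange} is attained at $k=0$. Therefore $\Theta(\lambda):=\prod_{j=1}^n\vartheta(\lambda-\xi_j)\le(Cn)^{2n}S(\lambda)$ on $\Lambda$, and
\begin{equation}\label{eq:theta}
\sum_\lambda|\widehat f(\lambda)|^2\Theta(\lambda)^2\le e^{Cn\ell}\|f\|_{L^2(E)}^2 .
\end{equation}

\medskip
\noindent\textbf{Step 3: Approximation by exponential polynomials.}
Fix $\lambda\in\Lambda$ and $0\le y\le3\tau$. Interpolate $\xi\mapsto e^{2\pi i\xi y}$ by a polynomial at those nodes $\xi_j$ for which $\tau|\lambda-\xi_j|\le1$, and evaluate at $\lambda$. If there are $k\ge0$ such nodes, the usual remainder estimate gives
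$$
\Big|e^{2\pi i\lambda y}-\sum_{j=1}^nc_j(\lambda)e^{2\pi i\xi_jy}\Big|\le\frac{(6\pi)^k}{k!}\Theta(\lambda)\le e^{6\pi}\Theta(\lambda),
$$
where the coefficients $c_j(\lambda)$ do not depend on $y$. Multiplying by $\widehat f(\lambda)e_\lambda(x)$ and summing, we get
$$
f(x+y)=p_x(y)+\mathcal R(x,y),
$$
where $p_x$ is an exponential polynomial with frequencies $\xi_1,\dots,\xi_n$. By Plancherel's theorem and \eqref{eq:theta},
\begin{equation}\label{eq:remainder}
\int_\T|\mathcal R(x,y)|^2\,dx\le e^{Cn\ell}\|f\|^2_{L^2(E)},\qquad0\le y\le3\tau .
\end{equation}

\medskip
\noindent\textbf{Step 4: Enlarging $E$.}
Let $Y$ be the set of $x\in\T$ such that $\{y\in[0,3\tau]:x+y\in E\}$ has measure at least $\eta\tau/4$. For $x\in Y$, Lemma \ref{lem:turan} applied to $p_x$ gives
$$
\int_0^{3\tau}|f(x+y)|^2\,dy\le(C/\eta)^{2n}\int_0^{3\tau}\big(|(\mathbf 1_Ef)(x+y)|^2+|\mathcal R(x,y)|^2\big)\,dy .
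$$
Integrate over $Y$, and use \eqref{eq:remainder} and $1/\eta\le e^{C\ell}$. This yields
\begin{equation}\label{eq:spread}
\int_\T|f(z)|^2\,\big|\{y\in[0,3\tau]:z-y\in Y\}\big|\,dz\le\tau e^{Cn\ell}\|f\|^2_{L^2(E)} .
\end{equation}

Call $w\in E$ \emph{sparse} if $\{y\in[-\tau,\tau]:w+y\in E\}$ has measure less than $\eta\tau/4$. Covering $\T$ by at most $2/\tau$ arcs of length $\tau$, we see that the sparse points have measure at most $\eta/2$. Let $E^+$ be the set of points $w+\tau$, where $w\in E\setminus(E-\tau)$ is not sparse. Then $E^+$ is disjoint from $E$, and $|E^+|\ge\eta/2$. If $z\in E^+$ and $2\tau\le y\le3\tau$, then $z-y\in Y$. By \eqref{eq:spread}, the set $\widetilde E=E\cup E^+$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $\Lambda\subset\Z$ be finite. Take the least integer $\ell\ge\ell_0$ with $|E|\ge2e^{-\ell}$. After at most $Cn\ell$ applications of Lemma \ref{lem:spreading}, all with this $\ell$, we reach a set to which \eqref{eq:large} applies. Hence $\|f\|_2\le e^{Cn^2\ell^2}\|f\|_{L^2(E)}$, which is \eqref{eq:main} with $B=2A+2$. Applying it to a sublevel set, we find that
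\begin{equation}\label{eq:smallball}
|\{|f|\le e^{-t}\}|\le2\exp\big(-(t/C)^{1/B}\big),\qquad t>0,\quad\|f\|_2=1 .
\end{equation}

Now let $G$ be any compact connected abelian group. By density, it suffices to treat a trigonometric polynomial $f$ of norm $1$. Since $\widehat G$ is torsion-free, the spectrum of $f$ generates a copy of $\Z^d$. The dual homomorphism $G\to\T^d$ is onto and preserves Haar measure, so we may assume that $G=\T^d$ and that $\Lambda$ is finite. Take $\omega=(1,N,\dots,N^{d-1})$. As $N\to\infty$, the closed curve $\{u\omega:u\in\T\}$ becomes dense in $\T^d$. Since $L^2_\Lambda$ is finite-dimensional, for large $N$ the map $\lambda\mapsto\omega\cdot\lambda$ is injective on $\Lambda$, and its image is Sidon with constant $2K$. Apply \eqref{eq:smallball}, with the constants corresponding to $2K$, to each function $u\mapsto f(x+u\omega)$. Integration in $x$ gives \eqref{eq:smallball} on $\T^d$. With $t=C\log^B(4/|E|)$, it shows that $|f|>e^{-t}$ on at least half of $E$. This proves \eqref{eq:main}.
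\end{proof}

\section{Three Examples}\label{sec:examples}

\subsection*{A Sidon set outside the scope of the earlier estimates}
Let
$$
H=\{4^{(k+1)^2}+4^j:\ k\ge1,\ k^2<j<(k+1)^2\}.
$$
The elements of $H$ have distinct $2$-adic valuations, so $H$ is quasi-independent. By Drury's union theorem \cite{Drury}, $\Lambda=H\cup(H+1)$ is a Sidon set. It fails \eqref{eq:R}, because the difference $1$ occurs infinitely often. It is not a finite union of Hadamard sets, because it has at least $2k$ elements between $4^{(k+1)^2}$ and $2\cdot4^{(k+1)^2}$.

\subsection*{The exponent is at least two}
We recall a standard example; compare \cite{NNS}. Choose $f$ of norm $1$, with spectrum in $\{1,2,4,\dots,2^k\}$, which vanishes to order at least $k$ at the origin. On $E=[0,4^{-k}]$, Taylor's formula gives
$$
|f|\le\sqrt{k+1}\,\frac{(2\pi\,2^{-k})^k}{k!}\le e^{2\pi}\sqrt{k+1}\;2^{-k^2}.
$$
So \eqref{eq:main} fails for the powers of two when $B<2$.

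\subsection*{Connectedness is necessary}
If $G$ is disconnected, it has a nontrivial character $\chi$ of finite order. The function $1-\chi$ has two frequencies and vanishes on a subgroup of positive measure.

\appendix

\section{Proofs of the Corollaries}

\begin{proof}[Proof of Corollary \ref{cor:log}]
Applying Theorem \ref{thm:main} to sublevel sets gives \eqref{eq:smallball} for every $f\in L^2_\Lambda$ of norm $1$. Also, $|\{|f|\ge e^t\}|\le e^{-2t}$. Integrate these two bounds against $qt^{q-1}\,dt$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:values}]
The set $\Lambda\cup\{0\}$ is Sidon with constant $2K+1$. The first claim is Corollary \ref{cor:log} with $q=1$, applied to the normalization of $x\mapsto F(re^{2\pi ix})-w$. If $\sum|a_n|^2=\infty$, the integral tends to infinity as $r\to1$. By Jensen's formula, the zeros of $F-w$ then violate the Blaschke condition.
\end{proof}

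\begin{proof}[Proof of Corollary \ref{cor:LS}]
By density we may write $F=\sum_\lambda f_\lambda e_\lambda$ as a finite sum, where each $f_\lambda$ has spectrum in $[-b,b]$. For $j\in\Z$ and $k\ge0$, put $P_{j,k}=\sum_\lambda f_\lambda^{(k)}(j)e_\lambda$. Since $b<\frac12$, the sampling theorem and Plancherel's theorem give
$$
\sum_j\|P_{j,0}\|^2_{L^2(\T)}=\|F\|_2^2,\qquad\sum_j\|P_{j,k}\|_{L^2(\T)}^2\le(2\pi b)^{2k}\|F\|_2^2 .
$$
For $0\le x\le1$ we have $F(j+x)=\sum_kx^kP_{j,k}(x)/k!$. Apply Theorem \ref{thm:main} to $P_{j,0}$ and the set $(E-j)\cap[0,1]$, and sum over $j$. We obtain
$$
\|F\|_2\le M\|F\|_{L^2(E)}+M(e^{2\pi b}-1)\|F\|_2 .
$$
The last term is at most $\frac12\|F\|_2$, and the corollary follows.
\end{proof}

\end{document}
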